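# Rational hypergeometric functions and the Cayley conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture of Cattani, Dickenstein and Sturmfels that the denominators of rational $A$-hypergeometric functions are products of resultants. We then determine, in every dimension and codimension, which discriminants do occur. We also prove that a lattice polytope whose dimension exceeds twice its degree is a Cayley polytope. The number of summands conjectured by Dickenstein and Nill holds for all spanning polytopes, and a linear bound with optimal constant holds for all lattice polytopes.

## 1. Introduction

Let $A=\{a_1,\dots,a_s\}\subset\mathbb Z^d$ consist of distinct points $a_i=(1,\alpha_i)$ spanning $\mathbb R^d$. Put $n=d-1\ge1$ and $m=s-d$. We use the following notation.

- $P=\operatorname{conv}(\alpha_i)$, and $K$ is the cone spanned by $A$, with interior $K^\circ$. The first coordinate of $w\in\mathbb R^d$ is $|w|$.
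- $L=\ker A\subset\mathbb C^s$, and $V=L^\perp$ is the row space of $A$.
- $X_A\subset\mathbb P^{s-1}$ is the toric variety of $A$, of dimension $n$ and codimension $m$.
- $\nabla\subset\mathbb C^s$ is the cone over the dual variety, and $\delta=\operatorname{codim}\nabla-1$ is the dual defect. If $\delta=0$, the equation of $\nabla$ is the discriminant $D_A$. By biduality it involves every variable.

Except in Theorem C and §6, we assume without loss of generality that $\mathbb ZA=\mathbb Z^d$.

Dickenstein and Sturmfels [DS] studied the case $m=2$. They characterized when $\delta>0$, and they examined the discriminants that are resultants, motivated by rational hypergeometric functions. We address the general conjectures connected with these two topics.

### Rational hypergeometric functions

A function is *$A$-hypergeometric of degree $\beta$* if it is killed by the left ideal $H_A(\beta)$ of the Weyl algebra $\mathcal D$ generated by
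$$\partial^u-\partial^v\quad(u,v\in\mathbb N^s,\ Au=Av)\qquad\text{and the entries of}\qquad \sum_i a_ix_i\partial_i-\beta .$$
Call $A$ *gkz-rational* if $\delta=0$ and some rational $A$-hypergeometric function has a pole along $\nabla$. Apart from variables, the irreducible factors of the denominators of rational $A$-hypergeometric functions are exactly the discriminants of the gkz-rational faces of $A$ [CDS, §3].

An *essential Cayley configuration* is a set $\bigcup_{j=0}^r\{e_j\}\times A_j$ with $A_j\subset\mathbb Z^r$, such that any $k\le r$ of the $A_j$ have a Minkowski sum of dimension at least $k$. Its discriminant is a sparse resultant.

Cattani, Dickenstein and Sturmfels showed that these configurations are gkz-rational, and conjectured that up to affine isomorphism there are no others [CDS, Conjectures 1.3 and 1.4]. They proved this for $m=1$ and for $n\le3$. Cattani, Dickenstein and Rodríguez Villegas proved it for $m=2$ [CDR].

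**Theorem A.** *The conjecture is false. Let $A$ be the configuration of ten points, with $n=6$ and $m=3$, whose lattice of relations is spanned by the rows of*
$$B=\begin{pmatrix}1&0&0&1&2&0&-1&0&-1&-2\\0&1&0&1&0&2&0&-1&-1&-2\\0&0&1&1&2&2&-1&-1&-2&-2\end{pmatrix}.$$
*Put $p=x_1x_4x_5^2x_8$, $q=x_2x_4x_6^2x_7$ and $\rho=x_7x_8x_9x_{10}^2$. Then*
$$F=\frac{x_5x_6x_7x_8x_{10}^2}{p^2+q^2+\rho^2-2pq-2p\rho-2q\rho-x_3x_4x_5^2x_6^2x_7x_8x_{10}^2}$$
*is $A$-hypergeometric with denominator $D_A$, but $A$ is not an essential Cayley configuration. There are also counterexamples for every even $n\ge8$ and every $m\ge3$.*

To state the correct criterion, let $g_r(P)$ be the $r$-th coefficient of Stanley's toric $g$-polynomial. It depends only on the face lattice of $P$. Define a polynomial on $L$ by
$$\operatorname{Hess}(y)=\det\sum_i y_i\alpha_i\alpha_i^{T}.$$
This is essentially the cuspidal form of [Fo].

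**Theorem B.** *The following are equivalent.*

1. *$A$ is gkz-rational.*
2. *$n=2r$ is even, $rP$ has no interior lattice point, and $g_r(P)\neq0$.*
3. *$n=2r$ is even, $rP$ has no interior lattice point, and $\operatorname{Hess}$ is a nonzero square in $\mathbb C[L]$.*

*In that case, for each $w\in K^\circ\cap\mathbb Z^d$, the rational $A$-hypergeometric functions of degree $-w$ form a one-dimensional space. The nonzero ones have denominator exactly $D_A^{\,|w|-r}$.*

Thus gkz-rationality depends only on the lattice polytope $P$, and it never occurs in odd dimension. The one-dimensionality was proved for $m=2$ in [CDR, Theorem 6.1]. We do not decide whether the original conjecture holds for $n=4$.

### The Cayley conjecture

Let $P\subset\mathbb R^n$ be any $n$-dimensional lattice polytope. Its *codegree* is the least integer $c\ge1$ such that $cP$ has an interior lattice point, and its *degree* is $\deg P=n+1-c$. It is *spanning* if its lattice points affinely generate $\mathbb Z^n$.

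Let $\ell(P)$ be the largest $\ell$ such that $P$ is a Cayley sum of $\ell$ lattice polytopes. Equivalently, $|\cdot|$ is a sum of $\ell$ nonzero integral linear forms that are nonnegative on $K$ [BN, Proposition 2.3]. So $\ell(P)\ge2$ means that $P$ has lattice width one.

Dickenstein and Nill conjectured that $\ell(P)\ge n+1-2\deg P$ [DN, Conjecture 1.2]. The following was known.

- The conjecture holds for smooth polytopes [DN] and for Gorenstein polytopes [HNP, DHNP]. See [KN] for a recent refinement.
- For simplices, Nill's pyramid theorem [Ni] gives a linear bound.
- For general $P$, Haase, Nill and Payne [HNP] bounded $n+1-\ell(P)$ by a quadratic polynomial in $\deg P$.
- Higashitani [Hi] found non-spanning counterexamples. He left open whether $n>2\deg P$ implies $\ell(P)\ge2$.

**Theorem C.** *Let $P$ be an $n$-dimensional lattice polytope and $A=\{1\}\times(P\cap\mathbb Z^n)$.*

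1. *The dual defect of $X_A$ satisfies $\delta\ge n-2\deg P$.*
2. *If $P$ is spanning, then $\ell(P)\ge n+1-2\deg P$.*
3. *If $n>2\deg P$, then $\ell(P)\ge2$, whether or not $P$ is spanning.*
4. *Always $\ell(P)\ge n+1-4\deg P$. No constant smaller than $4$ works.*

By part 1, the polytopes of Theorem B lie exactly on the border $n=2\deg P$.

**Sources of the methods.** The conic in §2 is the exceptional curve in the classification of toric surface patches with linear precision [BRS]. Studying hypergeometric systems by Fourier transform is standard; see for example [Re]. The Euler characteristic calculation in §4 is modelled on the Newton numbers of [GKZ, Ch. 11]. In §6 we combine non-splitting flags [CC, CD] with the linearity of contact loci, used for Cayley structures in [FI], and with sums of fractional parts of Landau type (cf. [CDR]).

## 2. The counterexample

Write $B=(I_3\mid C)$. Then $A=(-C^T\mid I_7)$ has ten distinct columns generating $\mathbb Z^7$, and its rows sum to $(1,\dots,1)$. A unimodular row operation puts it in the form of §1.

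**A series identity.** Let $\Delta=1-2(X+Y)+(X-Y)^2$. Put $\tau=X-Y$ and $\zeta=(X+Y)/\tau$. The generating function of the Gegenbauer polynomials gives $\Delta^{-\lambda}=\sum_NC_N^\lambda(\zeta)\tau^N$. Their classical expression as Jacobi polynomials is
$$C_N^\lambda(\zeta)=\frac{(2\lambda)_N}{(\lambda+\frac12)_N}\sum_{i+j=N}\binom{N+\lambda-\frac12}{i}\binom{N+\lambda-\frac12}{j}\Big(\frac{\zeta+1}2\Big)^i\Big(\frac{\zeta-1}2\Big)^j .$$
Hence
$$\Delta^{-\lambda}=\sum_{i,j\ge0}\frac{(2\lambda)_{i+j}\,(\lambda+\frac12)_{i+j}}{(\lambda+\frac12)_i\,(\lambda+\frac12)_j\;i!\,j!}X^iY^j .$$
Take $\lambda=k+1$ and use
$$(k+\tfrac32)_N=\frac{(2k+2N+1)!\;k!}{4^N(k+N)!\,(2k+1)!}.$$
Multiplying by $Z^k$ and summing over $k$ gives
$$\frac1{\Delta-Z}=\sum_{i,j,k\ge0}\frac{(i+k)!\,(j+k)!\,(i+j+2k+1)!\,(2i+2j+2k+1)!}{i!\,j!\,k!\,(i+j+k)!\,(2i+2k+1)!\,(2j+2k+1)!}X^iY^jZ^k. \tag{1}$$

**The function $F$ is hypergeometric.** Let $X,Y,Z$ be the Laurent monomials in $x$ whose exponents are the rows of $B$. Put $v^0=(0,0,0,0,1,1,-1,-1,-2,-2)$. Then $X=p/\rho$, $Y=q/\rho$ and $F=x^{v^0}/(\Delta-Z)$. So $F$ satisfies the Euler equations of degree $Av^0$.

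For $v\in\mathbb Z^{10}$ with $v_7,\dots,v_{10}<0$, set
$$[v]=\prod_{l\le6}\frac{x_l^{v_l}}{v_l!}\ \prod_{l\ge7}(-1)^{v_l}(-v_l-1)!\,x_l^{v_l},$$
where $1/v_l!=0$ if $v_l<0$. Then $\partial_l[v]=[v-e_l]$ for all $l$.

The integer vectors $v$ with $Av=Av^0$ and $v_1,\dots,v_6\ge0$ are exactly $v^0+(i,j,k)B$ with $i,j,k\ge0$. Their last four coordinates are negative and have even sum. By (1), $F$ is the sum of $[v]$ over these vectors. Therefore, for $u\in\mathbb N^{10}$,
$$\partial^uF=\sum_{\substack{Av=Av^0-Au\\ v_1,\dots,v_6\ge0}}[v].$$
The right side depends only on $Au$, so $F$ is $A$-hypergeometric.

**The denominator is $D_A$.** It has degree one in $x_3$ with coprime coefficients, so it is irreducible. It involves all ten variables, so it equals $D_A$ by Lemma 3.1 below.

**The configuration is not essential Cayley.** Otherwise $r=3$, and $A$ splits into four nonempty parts whose indicator vectors lie in $V$. The columns of $B$ in each part then sum to zero, and some part has at most two elements. But no column of $B$ is zero, and no two columns sum to zero. Since $D_A$ determines $X_A$ by biduality, $D_A$ is not a resultant.

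This proves Theorem A, except for its last sentence, which is proved in §5.

## 3. The leading term of a pole

**Lemma 3.1.** *Let $h=x_1-S(x_2,\dots,x_s)$ be a holomorphic germ such that all $\xi_i=\partial_ih$ are nowhere zero. Let*
$$\Phi=\sum_{k=1}^p c_k(x_2,\dots,x_s)\,h^{-k},\qquad c:=c_p\ne0,$$
*with holomorphic $c_k$. Suppose that $H_A(-w)\Phi$ consists of holomorphic functions, where $w=(|w|,w')\in\mathbb Z^d$.*

*Then $\xi_i=t^{\alpha_i}$ for a unique map $t$ to $(\mathbb C^*)^n$. On $\{h=0\}$ the vector $y=(x_it^{\alpha_i})_i$ lies in $L$, so $\{h=0\}\subset\nabla$. Moreover $\operatorname{Hess}(y)\neq0$, and*
$$p=|w|-\frac n2,\qquad c^2\operatorname{Hess}(y)=\mathrm{const}\cdot t^{2w'} .$$

*Proof.* We expand in powers of $h$ with coefficients depending only on $x_2,\dots,x_s$. Let $g(\partial)=\partial^u-\partial^v$ be a toric operator of order $k$. The coefficient of $h^{-p-k}$ in $g(\partial)\Phi$ gives $g(\xi)=0$. Since $\xi_1=1$, this yields $t$. Here, as we may, we have translated so that $\alpha_1=0$. The next coefficient gives
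$$\sum_ig_i(\xi)\,\partial_ic+\frac12\sum_{i,j}g_{ij}(\xi)\,h_{ij}\,c=0, \tag{2}$$
where subscripts on $g$ and $h$ denote partial derivatives.

Let $\theta_0=\sum x_i\partial_i$ and $\theta_j=\sum_i\alpha_{ij}x_i\partial_i$ for $1\le j\le n$. The coefficients of $h^{-p-1}$ and $h^{-p}$ in the Euler equations give
$$\theta_0h=h,\qquad\theta_jh=0,\qquad\theta_0c=(p-|w|)c,\qquad\theta_jc=-w'_jc. \tag{3}$$
The first two equations say that $y\in L$ on $\{h=0\}$. Since $x_i=y_it^{-\alpha_i}$ and $n+m=s-1$, the pair $(t,y)\in(\mathbb C^*)^n\times L$ is a system of local coordinates on $\{h=0\}$.

Put $H=\sum y_i\alpha_i\alpha_i^T$. Differentiating $\sum_jx_jt^{\alpha_j}\alpha_j=0$ gives
$$H\,\partial_i\log t=-\xi_i\alpha_i .$$
The $\alpha_i$ span $\mathbb C^n$, so $H$ is invertible and $h_{ij}=-\xi_i\xi_j\,\alpha_i^TH^{-1}\alpha_j$.

Let $b=u-v$. The vector field $\Xi_b=\sum b_i\xi_i^{-1}\partial_i$ satisfies $\Xi_bt=0$ and $\Xi_by=b$. Also
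$$g_i(\xi)=\xi^u\frac{b_i}{\xi_i},\qquad g_{ij}(\xi)=\xi^u\,\frac{u_iu_j-v_iv_j-\delta_{ij}b_i}{\xi_i\xi_j}.$$
Because $\sum u_i\alpha_i=\sum v_i\alpha_i$, the terms $u_iu_j-v_iv_j$ contribute nothing to (2). Equation (2) becomes
$$\Xi_bc+\frac c2\sum_ib_i\,\alpha_i^TH^{-1}\alpha_i=0,\qquad\text{that is,}\qquad \Xi_b(c^2\det H)=0 .$$

The vectors $b$ span $L$, so $R=c^2\det H$ depends only on $t$. In the coordinates $(t,y)$ we have $\theta_j=-t_j\partial/\partial t_j$, and $\theta_0$ is the Euler field of $L$. So (3) gives $R=\mathrm{const}\cdot t^{2w'}$ and $0=\theta_0R=(2p-2|w|+n)R$. ∎

We keep the normalization $\alpha_1=0$ of this lemma in §§4–5.

## 4. A simple $\mathcal D$-module

Write $\mathcal O=\mathbb C[x]$ and $M_w=\mathcal D/H_A(-w)$. For general facts on $\mathcal D$-modules we refer to [HTT].

Let $\mathcal D'=\mathcal D[\partial_1^{-1},\dots,\partial_s^{-1}]$ and $G=\mathcal D'/\mathcal D'H_A(0)$. The Fourier transform turns $\mathcal D'$ into the ring of differential operators on $(\mathbb C^*)^s$. It turns $G$ into the direct image of a rank-one connection on the closed subtorus $T\cong(\mathbb C^*)^d$ parametrized by $A$. This connection has integer exponents, so it is trivial.

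By Kashiwara's theorem, $G$ is simple over $\mathcal D'$. It has a unique simple $\mathcal D$-submodule $E$, namely the Fourier transform of the intersection cohomology module of $\overline T\subset\mathbb C^s$. Every $\partial_i$ is injective on $E$.

For $w\in\mathbb Z^d$, choose $v\in\mathbb Z^s$ with $Av=w$, and let $e_w\in G$ be the class of $\partial^v$. Then $1\mapsto e_w$ is an isomorphism $\mathcal D'\otimes_{\mathcal D}M_w\cong G$.

**Lemma 4.1.**

(a) *If a simple subquotient of $M_w$ is not isomorphic to $E$, some $\partial_i$ acts on it locally nilpotently. Its support is then invariant under translation in $x_i$.*

(b) *If $w\in K^\circ$, every simple quotient of $M_w$ is isomorphic to $E$, and $e_w\in E$.*

*Proof.* (a) The elements of a module killed by a power of $\partial_i$ form a submodule. So on a simple module $S$, each $\partial_i$ is injective or locally nilpotent. If all are injective, $S$ embeds in $\mathcal D'\otimes S$. This is a nonzero subquotient of $G$, hence equals $G$, and so $S\cong E$. If $\partial_i$ is locally nilpotent, then $S=\mathbb C[x_i]\otimes\ker\partial_i$, which gives the claim about the support.

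(b) Let $S\not\cong E$ be a simple quotient, and let $e$ be the image of $1$. Let $I\neq\emptyset$ be the set of $i$ for which $\partial_i$ is locally nilpotent on $S$. Let $\tau$ be the smallest face of $K$ containing all $a_i$ with $i\notin I$.

If $a_j\in\tau$, some positive multiple of $\sum_{i\notin I}a_i$ lies in $a_j+\mathbb NA$. If $j$ were in $I$, the toric equations would show that a power of $\prod_{i\notin I}\partial_i$ kills $e$, which is impossible. So there is a linear form $u$ with $u(a_i)=0$ for $i\notin I$ and $u(a_i)>0$ for $i\in I$.

For $i\in I$, the identity $x_i^k\partial_i^k=\prod_{l=0}^{k-1}(x_i\partial_i-l)$ shows that $x_i\partial_i$ is diagonalizable on $S$ with eigenvalues in $\mathbb N$. These operators commute, so $\sum u(a_i)x_i\partial_i$ has only nonnegative eigenvalues. But it acts on $e$ by $-u(w)<0$, a contradiction.

Finally, $\mathcal De_w$ contains $E$. The module $\mathcal De_w/E$ is a quotient of $M_w$ whose localization over $\mathcal D'$ vanishes. It therefore has no simple quotient, and so it is zero. ∎

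**Lemma 4.2.**

(a) *$E$ is regular holonomic, and its support contains $\nabla$.*

(b) *If $n\ge2\deg P$, then $E$ is a torsion $\mathcal O$-module.*

(c) *$\operatorname{Ext}^1_{\mathcal D}(E,\mathcal O)\ne0$ if and only if $n$ is even and $g_{n/2}(P)\neq0$.*

*Proof.* We use the following published results.

- The Fourier transform of a $\mathbb C^*$-equivariant regular holonomic module is regular holonomic and has the same characteristic variety. It corresponds to the Fourier–Sato transform of perverse sheaves [Bry, HK].
- On $\operatorname{Spec}\mathbb C[K\cap\mathbb Z^d]$, local intersection cohomology vanishes in odd degrees. Along the orbit of a face $\tau$ of $P$, its even Betti numbers are the coefficients of the $g$-polynomial of the dual interval $[\tau,P]^*$ [Fi]. The fixed point corresponds to $\tau=\emptyset$.
- The local $h^*$-polynomial
$$\ell^*_P(z)=\sum_{\emptyset\le\tau\le P}(-1)^{n-\dim\tau}\,h^*_\tau(z)\,g([\tau,P]^*;z)$$
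has degree at most $\deg P$ and satisfies $\ell^*_i=\ell^*_{n+1-i}$. Hence it vanishes if $n\ge2\deg P$ [BKN, §§2.4, 3.2].
- The $g$-polynomials of a polytope and of its dual have the same degree (Kalai; see [Bra, Theorem 4.5]).

The variety in the second item is the normalization of $\overline T$. So its intersection complex pushes forward to the intersection complex $\mathrm{IC}$ of $\overline T$.

(a) The characteristic variety contains the conormal variety of $\overline T$, which projects onto $\nabla$.

(b) The stalk at $x$ of the Fourier–Sato transform has Euler characteristic, up to sign,
$$\chi(\mathrm{IC}_0)-\chi\big(\{\xi:\langle x,\xi\rangle=1\},\mathrm{IC}\big).$$
For generic $x$, the hyperplane cuts the orbit of a nonempty face $\tau$ in the normalization in a hypersurface of Euler characteristic $(-1)^{\dim\tau}\operatorname{Vol}(\tau)$ [Ko]. Here $\operatorname{Vol}(\tau)=h^*_\tau(1)$ is the normalized volume. Summing over orbits shows that the generic rank of $E$ is $|\ell_P^*(1)|$, which is zero.

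(c) The Fourier transform of $\mathcal O$ is the delta module at the origin. By the Riemann–Hilbert correspondence,
$$\operatorname{Ext}^1_{\mathcal D}(E,\mathcal O)\cong\operatorname{Hom}(\mathrm{IC},\mathbb C_0[1])\cong H^{-1}(\mathrm{IC}_0)^* .$$
This is dual to the local intersection cohomology at the fixed point in degree $d-1=n$. Now apply the second and fourth items. ∎

## 5. Proof of Theorem B

We show that each of the three conditions is equivalent to the following.

> $(*)$ We have $\delta=0$, and $E$ embeds in $\mathcal O[1/D]/\mathcal O$, where $D=D_A$.

Note that if $n=2r$ and $rP$ has no interior lattice point, then $\deg P\le r$. In that case $E$ is torsion by Lemma 4.2(b).

**$(*)$ implies 1, 2 and 3.** Let $w\in K^\circ\cap\mathbb Z^d$. By Lemma 4.1(b), $e_w$ lies in $E$. Lift it to $F_w\in\mathcal O[1/D]$, homogeneous of degree $-w$.

Each toric operator sends $F_w$ to a polynomial of negative degree, hence to zero. So $F_w$ is hypergeometric with a pole along $\nabla$, which proves 1.

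Apply Lemma 3.1 at a general point of $\nabla$. The order of the pole is $|w|-n/2$, and it is a positive integer. So $n=2r$, and every $w\in K^\circ\cap\mathbb Z^d$ has $|w|>r$. Thus $rP$ has no interior lattice point.

If $F_w=R/D^p$, its leading coefficient is $c=R/(\partial_1D)^p$ restricted to $\nabla$. This is a rational function of $(t,y)$. By Lemma 3.1, $\operatorname{Hess}$ is a nonzero square in $\mathbb C(t,y)$, hence in $\mathbb C[L]$. This proves 3.

The preimage of $E$ in $\mathcal O[1/D]$ is a torsion-free extension of the torsion module $E$ by $\mathcal O$. It does not split, so Lemma 4.2(c) gives 2.

**1 implies $(*)$.** Let $F$ be a rational solution with a pole along $\nabla$. It is a semi-invariant of $T$, so its degree is some $-w\in\mathbb Z^d$. The image of $\mathcal DF$ in $Q=\mathbb C(x)/\mathcal O_{(D)}$ is a nonzero quotient of $M_w$.

A simple submodule of this image has support $\nabla$. Since $D$ involves every variable, Lemma 4.1(a) shows that this submodule is $E$. Every nonzero element of $Q$ has a nonzero polynomial multiple in the submodule $\mathcal O[1/D]/\mathcal O$. As $E$ is simple, it lies in that submodule.

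**2 implies $(*)$.** By Lemma 4.2(c) there is a non-split extension $0\to\mathcal O\to N\to E\to0$. The torsion submodule of $N$ meets $\mathcal O$ trivially. If it were nonzero, it would map isomorphically onto $E$ and split the extension. So $N$ is torsion-free. Since $E$ is torsion, we get $N\subset\mathbb C(x)$ and $E\subset\mathbb C(x)/\mathcal O$.

Some nonzero element of $E$ is killed by an irreducible polynomial $f$. By simplicity, $E\subset\mathcal O[1/f]/\mathcal O$. If $f$ did not involve $x_i$, then $\partial_i$ would be locally nilpotent on $E$. So $f$ involves every variable. Lemma 3.1, applied to $e_w$ for some $w\in K^\circ\cap\mathbb Z^d$, now gives $\{f=0\}=\nabla$.

**3 implies $(*)$.** The map $(\mathbb C^*)^n\times L\to\nabla$, $(t,y)\mapsto(y_it^{-\alpha_i})$, is an immersion where $\operatorname{Hess}(y)\ne0$. So $\delta=0$. The support of the simple torsion module $E$ is irreducible and contains $\nabla$, so it equals $\nabla$.

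Along a smooth dense open subset of $\nabla$, the module $E$ is the direct image of a nonzero regular connection. The dual local system of that connection is
$$\mathcal Hom_{\mathcal D^{\rm an}}\big(E^{\rm an},\,\mathcal O^{\rm an}(*\nabla)/\mathcal O^{\rm an}\big).$$
Fix $w\in K^\circ\cap\mathbb Z^d$. A local homomorphism is determined by the image of the generator $e_w$. By Lemma 3.1, a nonzero image has pole order exactly $|w|-r$. So the image is determined by its coefficient of that order, which is a constant multiple of $t^{w'}/\sqrt{\operatorname{Hess}(y)}$.

This function is single-valued, because $t^{\alpha_i}=\partial_iD/\partial_1D$ and $\operatorname{Hess}$ is a square. Hence the connection is trivial of rank one.

A simple submodule of $\mathcal O[1/D]/\mathcal O$ also comes from the trivial rank-one connection on a dense open subset of $\nabla$. A simple holonomic module is determined by its restriction to any open set meeting its support, so this submodule is isomorphic to $E$.

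**Uniqueness.** Assume $(*)$. Let $F\ne0$ be a rational solution of degree $-w$ with $w\in K^\circ$. It has negative total degree, so it is not a polynomial.

Let $f$ be an irreducible factor of its denominator. The image of $\mathcal DF$ in $\mathbb C(x)/\mathcal O_{(f)}$ is a nonzero quotient of $M_w$ supported on $\{f=0\}$. By Lemma 4.1(b) it maps onto $E$, so $f$ is a scalar multiple of $D$.

By Lemma 3.1 the denominator is $D^{|w|-r}$, and the leading coefficient is determined up to a scalar. For a suitable $\lambda$, the solution $F-\lambda F_w$ thus has a pole of smaller order, so it is zero. ∎

### The remaining counterexamples in Theorem A

Let $A$ be gkz-rational of dimension $2r$. Choose $\eta\in\mathbb Z^s\setminus V$ and $k\ge1$, and put
$$A^+=\{(a_i,0,\eta_i):1\le i\le s\}\cup\{(0,1,j):0\le j\le k\}\subset\mathbb Z^{d+2}.$$
This configuration generates $\mathbb Z^{d+2}$, and it has dimension $2r+2$ and codimension $m+k-1$.

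An interior lattice point $(w,c,c')$ of its cone has $w\in K^\circ$ and $c\ge1$. So its height $|w|+c$ is at least $r+2$.

The relations of $A^+$ are the pairs $(y,z)$ with $y\in L$, $\sum z_j=0$ and $\sum jz_j=-\eta\cdot y$. In the Hessian matrix, the row of the first new coordinate has only one nonzero entry, namely $-\eta\cdot y$ in the last column. Hence
$$\operatorname{Hess}_{A^+}(y,z)=-(\eta\cdot y)^2\operatorname{Hess}_A(y).$$
By Theorem B, $A^+$ is gkz-rational.

Let $\ell(A)$ be the largest number of parts in a partition of $A$ whose indicator vectors lie in the row space. We claim that $\ell(A^+)\le\ell(A)+1$. Take such a partition of $A^+$.

- Suppose all new points lie in one part. Then the indicator forms do not involve the last coordinate. They restrict to such a partition of $A$, and at most one part is lost.
- Otherwise $k=1$, because a two-valued affine function on three collinear points is constant. Neither new point forms a part by itself, since both occur in a relation. Merge their two parts and restrict to $A$. Exactly one part is lost.

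The example of §2 has $\ell(A)\le r=3$, whereas an essential Cayley configuration has $\ell(A)\ge r+1$. The construction preserves the inequality $\ell(A)\le r$. Iterating it gives counterexamples for all even $n\ge8$ and all $m\ge3$. ∎

## 6. Proof of Theorem C

In this section $\mathbb ZA$ may have finite index in $\mathbb Z^d$. Everything follows from one rounding statement.

**Proposition 6.1.** *There are a partition $A=Z_0\sqcup\dots\sqcup Z_\delta$ into nonempty sets and integers $d_0,\dots,d_\delta$ with sum $d$, such that:*

(a) *the indicator function of $Z_j$ is the restriction of a linear form $u_j$ on $\mathbb R^d$;*

(b) *for every $w\in\mathbb R^d$, the coset $w+\mathbb ZA$ contains a point $w'\in K^\circ$ with $u_j(w')\le(d_j+1)/2$ for all $j$.*

*Proof.* For a single point take $d_0=1$. Suppose that some $a_i$ is not in the span of the others. Then $X_A$ is a cone over $X_{A\setminus a_i}$, and its defect is larger by one. Use induction, adding the part $\{a_i\}$ with $d_j=1$. We may therefore assume that all coordinate functions $b_1,\dots,b_s$ on $L$ are nonzero.

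**Step 1: a flag.** For a flag $0=W_0\subset W_1\subset\cdots$ of subspaces of $L^*$ spanned by some of the $b_i$, with $\dim W_k=k$, put
$$F_k=\{i:b_i\in W_k\setminus W_{k-1}\},\qquad\sigma_k=\sum_{i\in F_k}b_i .$$
The flag is *non-splitting* if $\sigma_k\notin W_{k-1}$ for every $k$. The maximal length of a non-splitting flag is $\kappa=m-1-\delta$. This is [CD, (1.1) and (1.3)], which builds on [DFS, CC].

Fix a non-splitting flag of length $\kappa$ and extend it to a complete flag. The classes $F_1,\dots,F_m$ partition $\{1,\dots,s\}$.

Choose $z_k\in L\cap\mathbb Z^s$ annihilated by $W_{k-1}$ but not by $W_k$. Its coordinates vanish on $F_1\cup\dots\cup F_{k-1}$ and are all nonzero on $F_k$. For $k\le\kappa$, their sum over $F_k$ is nonzero.

**Step 2: the partition.** Regard $\mathbb C^s$ as an algebra under coordinatewise multiplication. Let $U$ be the subalgebra spanned by the indicator vectors $\mathbf 1_{F_k}$. A vector $\sum c_k\mathbf 1_{F_k}$ lies in $V$ exactly when $\sum c_k\sigma_k=0$. Since $\sigma_1,\dots,\sigma_\kappa$ are independent,
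$$\dim(U\cap V)\le\delta+1. \tag{4}$$

A generic $y\in L$ is a smooth point of $\nabla$, because the torus translates of $L$ are dense in $\nabla$. By the biduality theorem [GKZ, Ch. 1], the contact locus of the hyperplane $y$ with $X_A$ is a projective linear space of dimension $\delta$. Its cone $\Pi_y$ contains $\mathbf 1=(1,\dots,1)$.

Points $\xi\in\Pi_y$ near $\mathbf 1$ lie in the torus $T$ parametrized by $A$. The tangent space of $T$ at $\xi$ is $\xi V$, so tangency means $y\xi\in L$. Hence $\Pi_y\subset y^{-1}L$. For $v\in\Pi_y$ and small $\varepsilon$ we also have $\log(\mathbf 1+\varepsilon v)\in V$. Expanding in $\varepsilon$ gives
$$v\in V\quad\text{and}\quad v^2\in V\qquad\text{for all }v\in\Pi_y. \tag{5}$$

Put $y(\varepsilon)=\sum_k\varepsilon^{m-k}z_k$. As $\varepsilon\to0$, the vector $\varepsilon^{m-k}z_k/y(\varepsilon)$ tends to $\mathbf 1_{F_k}$. So $y(\varepsilon)^{-1}L$ tends to $U$ in the Grassmannian. After perturbing, we find a sequence of generic $y$ along which $y^{-1}L\to U$ and $\Pi_y$ converges to a subspace $\Pi$.

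This limit has dimension $\delta+1$, contains $\mathbf 1$, lies in $U$, and satisfies (5). By (4), $\Pi=U\cap V$. By (5), $\Pi$ is therefore closed under squaring, so it is a unital subalgebra. Hence it is spanned by the indicator vectors of a partition $Z_0,\dots,Z_\delta$, in which each part is a union of classes $F_k$. This proves (a).

The $b_i$ in each part sum to zero. So the last class $F_k$ in a part has $\sigma_k\in W_{k-1}$, which forces $k>\kappa$. There are exactly $\delta+1$ indices $k>\kappa$. Thus *each part contains exactly one class $F_k$ with $k>\kappa$.*

Let $c_j$ be the number of classes in $Z_j$, and put $d_j=|Z_j|-c_j$. Then $\sum d_j=s-m=d$.

**Step 3: rounding.** Let $\langle x\rangle\in(0,1]$ be the representative of $x$ modulo $1$. Write $w=\sum y_ia_i$ with $y\in\mathbb R^s$, and fix $\varepsilon>0$.

For $k=1,\dots,m$ in turn, we replace $y$ by $y+tz_k$ for a suitable $t\in[0,1]$. This changes neither $w$ nor the coordinates in earlier classes. The function
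$$\varphi(t)=\sum_{i\in F_k}\langle y_i+tz_{k,i}\rangle$$
has mean $|F_k|/2$ on $[0,1]$, because these $z_{k,i}$ are nonzero integers.

- If $k>\kappa$, choose $t$ with $\varphi(t)\le|F_k|/2$.
- If $k\le\kappa$, then modulo $1$ the function $\varphi$ is affine with nonzero integer slope. So the fractional part of $\varphi-\inf\varphi$ has mean $1/2$. A nonnegative number is at least its fractional part, so $\inf\varphi\le(|F_k|-1)/2$. Choose $t$ with $\varphi(t)\le(|F_k|-1)/2+\varepsilon$.

Finally set $w'=\sum\langle y_i\rangle a_i$. This point lies in $K^\circ\cap(w+\mathbb ZA)$, and
$$u_j(w')\le\frac{|Z_j|-(c_j-1)}2+m\varepsilon=\frac{d_j+1}2+m\varepsilon .$$
Since $u_j(w')$ lies in the discrete set $u_j(w)+\mathbb Z$, a small enough $\varepsilon$ gives (b). ∎

Now let $c=d-\deg P$ be the codegree, and note that $\sum u_j=|\cdot|$.

**Parts 1 and 2.** Taking $w=0$ gives $2c\le d+\delta+1$, which is part 1. If $P$ is spanning, every $u_j$ is integral on $\mathbb Z^d=\mathbb ZA$. So $\ell(P)\ge\delta+1$, which gives part 2.

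**Part 3.** Define characters $\chi_j=e^{2\pi iu_j}$ of the finite group $\Gamma=\mathbb Z^d/\mathbb ZA$. Put
$$N(w)=\#\{j:\chi_j(w)=(-1)^{d_j+1}\}.$$
Apply Proposition 6.1 to $w\in\mathbb Z^d$ and to $-w$. We obtain interior lattice points $w'$ and $w''$. The number $u_j(w')+u_j(w'')$ is an integer, and it is at most $d_j+1$. Equality forces $\chi_j(w)=(-1)^{d_j+1}$. Hence $2c\le|w'|+|w''|\le d+N(w)$, that is,
$$d-2\deg P\le N(w)\qquad\text{for all }w\in\Gamma. \tag{6}$$

Suppose that $\ell(P)=1$. Then no nonempty subsum of $u_1,\dots,u_\delta$ is integral, since such a subsum and its complement in $|\cdot|$ would give $\ell(P)\ge2$. By orthogonality of characters, the product
$$\prod_{j=1}^\delta\big(1-(-1)^{d_j+1}\chi_j\big)$$
has mean $1$ on $\Gamma$. At a point $w$ where it is nonzero, $N(w)\le1$. Now (6) gives $n\le2\deg P$.

**Part 4.** Let $e$ be the number of trivial characters among the $\chi_j$. The corresponding $u_j$ are integral, so $e\le\ell(P)$. A nontrivial character takes a given value on at most half of $\Gamma$. Averaging (6) and using $\delta+1\le d$, we get
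$$d-2\deg P\le e+\frac{\delta+1-e}2\le\frac{d+e}2 .$$
So $\ell(P)\ge e\ge d-4\deg P$.

For optimality we use simplices built from binary codes, as in [Hi]. Fix $t\ge1$ and let $d=2^\nu-1$ with $\nu$ large. Let $C\subset\mathbb F_2^d$ be the dual of the narrow-sense BCH code of designed distance $2t+1$. Then $C^\perp$ contains $\mathbf 1$ and has minimum distance at least $2t+1$. By the Carlitz–Uchiyama bound, every nonzero weight of $C$ is within $(t-1)2^{\nu/2}$ of $2^{\nu-1}$ [MS, Ch. 9].

Let $P=\operatorname{conv}(e_1,\dots,e_d)$ in the lattice $\mathbb Z^d+\frac12C$. The height is the coordinate sum, which is integral because all weights of $C$ are even.

The degree of a lattice simplex is the largest height of a lattice point in its half-open fundamental parallelepiped. Here this is half the largest weight of $C$, so $\deg P=(\frac14+o(1))d$ as $\nu\to\infty$.

Each form in a Cayley decomposition is a nonzero $0/1$ vector lying in $C^\perp$. So $\ell(P)\le d/(2t+1)$, and
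$$\liminf_{\nu\to\infty}\frac{d-\ell(P)}{\deg P}\ge\frac{8t}{2t+1}.$$
The right side tends to $4$ as $t\to\infty$. ∎

The proposition also gives the covering radius inequality conjectured by Codenotti, Santos and Schymura [CSS, Conjecture A].

**Corollary 6.2.** *The covering radius of $P$ is at most $(n+\delta)/2$. If $P$ has an interior lattice point, it is at most $n/2$.*

*Proof.* Translate so that $(1,0)\in Z_0$. Given $x\in\mathbb R^n$ and $0<\varepsilon<1$, choose $w=(\theta,x)$ with $u_0(w)\equiv(d_0-1)/2+\varepsilon\pmod 1$. The point $w'$ of Proposition 6.1 then has $u_0(w')\le(d_0-1)/2+\varepsilon$, so $|w'|\le(n+\delta)/2+\varepsilon$. Thus $x+\mathbb Z^n$ meets $((n+\delta)/2+\varepsilon)P$.

If $P$ has an interior lattice point, every $u_j$ is positive there. That point then lies in every $Z_j$, so $\delta=0$. ∎
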